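\documentclass{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\half}{[\tfrac12]}

\begin{document}

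\title[Special generic maps away from small primes]{Special Generic Maps of Homotopy Spheres and the Gromoll Filtration Away from Small Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every integer $\ell\geq 2$ we find a constant $C$ with the following property. A homotopy $n$-sphere whose order has no prime factor $\leq \ell$ has Gromoll filtration at least $n-n/\ell-C$, and hence admits special generic maps into $\R^q$ for all $q\leq n-n/\ell-C$. The sphere need not bound a parallelizable manifold. The general bound that follows from the published concordance stable range is about $n/4$.

We deduce this from the surjectivity of $\pi_n\Top(k)\to\pi_n\Top$ for $n\leq \ell(k-C)$ after inverting $\ell!$. The proof shows that, apart from algebraic $K$-theory, the cells of an iterated loop space of $\Top/\Top(d)$ lie in narrow bands in a large range of degrees.
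\end{abstract}

\maketitle

\section{Introduction}

A \emph{special generic map} is a smooth map whose only singularities are definite folds. For a closed manifold $M^n$, write $S(M^n)$ for the set of those $q\in\{1,\dots,n\}$ such that $M^n$ has a special generic map into $\R^q$. Saeki \cite[Problem 5.3]{S} asked for a study of this invariant. We consider the following case.

\begin{problem}\label{problem}
Determine $S(\Sigma^n)$ for a homotopy sphere $\Sigma^n$ of dimension $n\geq 7$.
\end{problem}

For exotic $\Sigma^n$, the set $S(\Sigma^n)$ contains $1,2,n$ and omits $n-3,n-2,n-1$ \cite{S}. Wrazidlo \cite{Wr} calls a special generic map \emph{standard} if its Stein factorization is a disc. He proved that a sphere of Gromoll filtration at least $q$ has standard special generic maps into $\R^1,\dots,\R^q$. This leads to the older question of how deep a homotopy sphere lies in the Gromoll filtration.

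By Cerf \cite{Ce} the depth is at least $2$, and by Weiss \cite{W1} it is exactly $2$ for the Milnor spheres. Particular spheres of great depth have been constructed by plumbing \cite{ABK} and by compositions and Toda brackets \cite{CS,CSS}. Further computations are in \cite{Wa}. For an arbitrary sphere of odd order, the splitting theorem of Burghelea and Lashof \cite{BL2} together with Igusa's stability theorem \cite{I} gives depth about $n/4$. That method is confined to the concordance stable range. Our main result goes far beyond this range.

\begin{theorem}\label{main}
For every $\ell\geq2$ there is a constant $C=C(\ell)$ with the following property. Let $n\geq 7$, and let $\Sigma^n$ be a homotopy sphere whose order in $\Theta_n$ has no prime factor $\leq\ell$. Then
\begin{enumerate}[$(i)$]
\item the Gromoll filtration of $\Sigma^n$ is at least $n-n/\ell-C$, and
\item $\Sigma^n$ admits a standard special generic map into $\R^q$ for $1\leq q\leq n-n/\ell-C$.
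\end{enumerate}
\end{theorem}

Thus every sphere of odd order has depth at least $n/2-C(2)$. For an odd prime $p$, the entire $p$-primary part of $\Theta_n$, including the part detected in the cokernel of $J$, has depth at least $\frac{p-2}{p-1}n-C(p-1)$.

Theorem \ref{main} follows from a result on the group $\Top(k)$ of homeomorphisms of $\R^k$.

\begin{theorem}\label{top}
For every $\ell\geq 2$ there is a constant $C=C(\ell)$ such that, for all $k\geq1$ and $2\leq n\leq \ell k$, after inverting $\ell!$
\begin{enumerate}[$(i)$]
\item the map $\pi_n(\Top/\Top(k))\to\pi_n(\Top/\Top(k+C))$ is zero, and
\item the map $\pi_n\Top(k+C)\to\pi_n\Top$ is surjective.
\end{enumerate}
\end{theorem}

The closest earlier result is rational. Following Weiss \cite{W3}, Krannich and Kupers \cite{KK} proved that $\Top(k)\to\Top$ is surjective on all rational homotopy groups for $k\geq 6$. Since $\Theta_n$ is finite, this says nothing about Problem \ref{problem}. For $\ell\geq3$, the analogue of Theorem \ref{top} for orthogonal groups is false even rationally.

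We follow the strategy of Weiss \cite{W3}, which compares the moduli spaces of Galatius and Randal-Williams \cite{GRW} with embedding calculus. In this way Kupers and Randal-Williams \cite{KRW2} found that the rational homotopy groups of $\Top/\Top(2r)$ lie in bands; see \cite{KrRW} for odd dimensions. Homotopy groups with torsion cannot be expected to do so, but we show that \emph{cells} do. Once a contribution from the $K$-theory of the sphere spectrum is removed, the $p$-local cells of $\Omega^{d+2}(\Top/\Top(d))$ lie near multiples of $d$, up to dimension about $(p-2)d$. Stabilization kills the $K$-theory by a reflection argument of the kind used in \cite{BL2,KrRW}. It also moves the bands upwards. By cellular approximation it therefore maps each band into the lower bands, and a bounded number of stabilizations is null.

Section \ref{prelim} sets up the moduli spaces and separates off $K$- and $L$-theory. Section \ref{systems} introduces a class of local systems whose homology lies in bands. Section \ref{bands} shows that embedding calculus produces systems of this class. The two theorems are proved in Section \ref{proofs}, and Section \ref{applications} contains applications.

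\subsection*{Notation}
Put $Y_k=\Top/\Top(k)$. Let $\Sph$ be the sphere spectrum, $G$ its space of self-equivalences, and $\Sym_m$ the symmetric group. Fibres are homotopy fibres. In Sections \ref{prelim}--\ref{bands} we fix $\ell\geq2$ and a prime $p>\ell$, and we let $d=2r$ with $r\equiv6 \bmod 8$. Chains $C_*$ and homology have coefficients in $\Fp$ unless stated otherwise.

Our constructions depend on $p$, $r$ and a genus $g$. A quantity is \emph{bounded}, or $O(1)$, if it has a bound independent of $p$, $r$ and $g$. We take $r$ large compared with these bounds, and $g$ large compared with $r$.

\section{Preliminaries}\label{prelim}

\subsection{The Gromoll filtration}\label{gromoll}
A homotopy $n$-sphere has Gromoll filtration at least $n-k$ if it lies in the image $\Gamma^n_{n-k}$ of the Gromoll map
\[
\pi_{n-k-1}\Diff_\partial(D^k)\longrightarrow\pi_0\Diff_\partial(D^{n-1})\cong\Theta_n .
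\]
For $5\leq k<n$ and $n\geq 7$, Morlet's equivalence identifies this map with the stabilization $\pi_n(\Top(k)/O(k))\to\pi_n(\Top/O)$. See \cite{BL1}, \cite[Section 2]{CS} and \cite[Essay V]{KS}.

\subsection{Moduli spaces of framed manifolds}\label{moduli}
Let $W$ be the complement of an open disc in $\#^g S^r\times S^r$. Write $\partial W=S^{d-1}$ as the union of hemispheres $\partial_-$ and $\partial_+$, and put $K=W/\partial_-\simeq\bigvee_{2g}S^r$. The manifold $W$ has a smooth framing that agrees along $\partial_-$ with the standard framing of $D^d$. It is unique up to homotopy because $\pi_rO(d)=0$.

Consider the moduli space of topological manifolds homeomorphic to $W$ relative to the boundary, with a topological framing that is standard along $\partial_-$. Let $E_g$ be the component of the smooth framing. Every isometry of the intersection form is realized by a diffeomorphism \cite{Kr}, so $\pi_1E_g\to O_{g,g}(\Z)$ is onto.

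Let $\Emb^{\rm fr}$ be the monoid of smooth self-embeddings of $W$ that fix $\partial_-$, equipped with a homotopy from the pulled-back framing to the given one. Then $E_g$ is the classifying space of the submonoid of homotopy equivalences in $\Emb^{\rm fr}$. This is the framed form of Weiss's fibre sequence \cite{W3,Ku,KRW2,KK}. Indeed, the complement of such an embedding is a disc, so the Alexander trick identifies homeomorphisms with topological self-embeddings. Smoothing theory \cite{La} then identifies framed topological embeddings with framed smooth ones.

Restricting the framing to $\partial_+$ gives a map $E_g\to\Omega^{d-1}\Top(d)$. The Pontryagin--Thom class of the framed sphere $\partial W$ is the image of this restriction under $J\colon\Omega^{d-1}\Top(d)\to\Omega^{d-1}G$. The framed manifold $W$ provides a null-homotopy of that class. We obtain a map
\begin{equation}\label{PT}
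E_g\longrightarrow \fib(J)=\Omega^d(G/\Top(d))
\end{equation}
over $\Omega^{d-1}\Top(d)$. On fibres it is the parametrized Pontryagin--Thom map, from framed manifolds with fixed framed boundary to $\Omega^\infty\Sigma^{-d}\Sph$. By smoothing theory the component of $W$ in this fibre is a moduli space of \emph{smooth} framed manifolds.

\begin{theorem}[Galatius--Randal-Williams \cite{GRW}]\label{grw}
Let $W'$ be the framed manifold $W$ with finitely many open discs removed, possibly none. Let $\mathcal M$ be its component in the moduli space of smooth framed manifolds with fixed framed boundary. The non-empty fibres of the Pontryagin--Thom map $\mathcal M\to\Omega^\infty\Sigma^{-d}\Sph$ are integrally acyclic in a range of degrees tending to infinity with $g$.
\end{theorem}

Translate \eqref{PT} to the base point component, and let $E$ be the colimit of the $E_g$ under boundary connected sum. Let $Q$ be the covering of $\Omega^d_0(G/\Top(d))$ that corresponds to the image of $\pi_1E$. It is a simple space, of finite type by \cite{Ku}. Put
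\[
A_g=\fib(E_g\to Q),\qquad A=\fib(E\to Q).
\]
By Theorem \ref{grw}, $A_g$ is acyclic in a range tending to infinity, and $A$ is acyclic. Over $A_g$ there is a smooth framed $W$-bundle with trivialized boundary.

\subsection{Forms over the sphere spectrum}\label{forms}
Let $\sigma$ be the sign representation of $\Sym_2$. Collapsing onto a neighbourhood of the diagonal and using the framing gives an equivariant map $W\times W\to S^{d\sigma}$. On $X=\fib(\Sigma^\infty W_+\to\Sph)\simeq\Sigma^\infty K$ it induces a form
\[
\lambda\in\Map(X\wedge X,\Sigma^\infty S^{d\sigma}\half)^{h\Sym_2}
\]
that refines the intersection form. This construction is natural for framed embeddings. It thus defines a map $E_g\to B_g$, where $B_g$ is the component of $(X,\lambda)$ in the space of spectra with such a form. As $\pi_1\Sph\half=0$, we have $\pi_1B_g=O_{g,g}(\Z)$.

Let $B=\operatorname{colim} B_g$, and let $R=B^+$ be the base point component of the group completion of $\coprod B_g$. Since $E\to Q$ is acyclic, the map $E\to B\to R$ factors through a map $\kappa\colon Q\to R$. Put
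\[
\Phi=\fib(\kappa).
\]

We need the homotopy type of $R\half$. Since $r$ is even, $r$-fold desuspension identifies our forms with $\Sph\half$-valued symmetric forms on free $\Sph$-modules. The map from the corresponding space of hyperbolic quadratic forms is a $\Z\half$-homology equivalence, because its fibre is connected with finite $2$-groups as homotopy groups. By \cite[Theorem B]{HS} we get $R\half\simeq\Omega^\infty_0\mathrm{GW}^q(\Sph)\half$.

The fibre sequence $\mathrm K(\Sph)_{h\Sym_2}\to\mathrm{GW}^q(\Sph)\to \mathrm L^q(\Sph)$ is split by the forgetful map after inverting $2$, and $\mathrm L^q(\Sph)\simeq \mathrm L^q(\Z)$ \cite{C9}. Taking the positive minus the negative definite part of the real form gives a map $R\to BO$. It induces isomorphisms $\mathrm L_j^q(\Z)\half\cong\pi_jBO\half$ for $j>0$, by Karoubi's periodicity theorem \cite{Ka}. Consequently
\begin{equation}\label{split}
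R\half\simeq R_K\times BO\half ,
\end{equation}
where $R_K$ is a retract of $\Omega_0^\infty \mathrm K(\Sph)\half$, and the projection to $R_K$ depends only on the underlying spectrum $X$.

\begin{proposition}\label{psi}
After localizing at $p$, there are a space $\Psi_d$ of finite type and a map $\Psi_d\to\Omega^{d+2}Y_d$ with the following properties.
\begin{enumerate}[$(i)$]
\item The spaces $\Psi_d$ and $\Omega^2\Phi$ have equivalent Postnikov sections.
\item If a pointed map from a finite-dimensional complex to $\Omega^{d+2}Y_d$ factors through $\Omega^{d+2}Y_{d-1}$, then it lifts to $\Psi_d$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\kappa=(\kappa_K,\kappa_L)$ according to \eqref{split}. Define $\Psi_d$ to be the fibre of
\[
\Omega^{d+2}Y_d\longrightarrow\Omega^{d+2}(G/\Top(d))=\Omega^2Q\xrightarrow{\ \kappa_K\ }\Omega^2R_K .
\]
It is of finite type by \cite{Ku,Dw}. We will use twice that two maps from $Q$ to an infinite loop space which are homotopic on every $E_g$ are homotopic on every skeleton. This holds because $Q$ has finite skeleta and $\Sigma^\infty Q\simeq\operatorname{colim}\Sigma^\infty E_g$.

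$(i)$ Consider the bundle of closed topological manifolds $W\cup D^d$ over $E_g$. Its class in $\Omega^{\infty+d}M\mathrm{STop}$ is the difference of two null-homotopies of the class of $\partial W$. One is the null-homotopy used in \eqref{PT}. The other is given by $D^d$, and is induced by the canonical null-homotopy of $\mathrm{STop}\to G\to\Omega^\infty M\mathrm{STop}$. Hence this class is the composite
\[
E_g\to\Omega^d(G/\Top(d))\to\Omega^d(G/\Top)\to\Omega^{\infty+d}M\mathrm{STop}.
\]
By the family signature theorem \cite[Section 3]{RW}, the Sullivan orientation $M\mathrm{STop}\to KO\half$ takes this class to $\kappa_L$, up to Bott periodicity and the automorphism $\psi^2$. That theorem holds modulo phantom maps, which do not affect finite skeleta. On the other hand, the Sullivan orientation induces an equivalence $G/\Top\half\simeq BO\half$ \cite[Chapters 4 and 5]{MM}. On every skeleton, $\kappa_L$ is therefore the projection $Q\to\Omega_0^d(G/\Top)\half$ followed by an equivalence. The fibre of $G/\Top(d)\to G/\Top$ is $Y_d$, so $(i)$ follows.

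$(ii)$ Let $\rho$ be a reflection of $\R^d$ that preserves $\partial_\pm$. It acts on framed manifolds by changing the identification of the boundary with $S^{d-1}$ and composing the framing with $\rho$. It preserves $E_g$, since it extends to a diffeomorphism of $W$ and the smooth framing is unique. It does not change $X$.

The map \eqref{PT} is equivariant if $\rho$ acts on the target by reflecting one loop coordinate and applying the conjugation $c_\rho$ of $G/\Top(d)$. Let $\rho_Q$ be the induced self-map of $Q$. Then $\kappa_K\rho_Q\simeq\kappa_K$ on every skeleton.

Regard $Y_d$ as the value at $\R^d$ of the functor $V\mapsto\fib(B\Top(V)\to B\Top(V\oplus\R^\infty))$. The reflection in the last coordinate fixes the image of $Y_{d-1}$, and all reflections are isotopic. So if $f\colon\Sigma^2Z\to Q$ is adjoint to a map as in $(ii)$, then $c_\rho f=f$. Thus $\rho_Qf=-f$ in the group $[\Sigma^2Z,Q]$. It follows that $\kappa_Kf=-\kappa_Kf$, and so $\kappa_Kf=0$.
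\end{proof}

\subsection{Three towers}\label{towers}
We use the following natural towers.

\begin{enumerate}[(a)]
\item A simply connected pointed space $Z$ has a tower of principal fibrations $P_iZ$ with $P_1Z=\Omega^\infty\Sigma^\infty Z$. Its layers are $\Omega^\infty\mathbb D_iZ$, where $\mathbb D_iZ=(\partial_i\wedge Z^{\wedge i})_{h\Sym_i}$ and $\partial_i$ is a finite wedge of $(1-i)$-spheres. If $Z$ is $c$-connected, then $Z\to P_iZ$ is $(i+1)c$-connected \cite{Go,AM}.

\item For a connected spectrum $\mathbb X$, the spectrum $\Sigma^\infty\Omega^\infty\mathbb X$ is the limit of a tower with layers $(\mathbb X^{\wedge i})_{h\Sym_i}$, $i\geq 1$ \cite{AK}.

\item The space $\Emb^{\rm fr}$ has a tower $T_m$ with $T_1=\Map_*(K,K)$, and the map $\Emb^{\rm fr}\to T_m$ is $(m(r-2)+1-r)$-connected \cite{W2,GW,GK,KRW2}. For $m\geq2$, the fibre of $T_m\to T_{m-1}$ over the identity is $L_m=\Gamma_m(Z_m)$. Here $Z_m$ is the fibration over the ordered configuration space $\mathrm{Conf}_m(W)$ whose fibre at $x$ is the total fibre, based at $x$, of the cube $I\mapsto\Emb(I,W)$, $I\subset\{1,\dots,m\}$. The symbol $\Gamma_m$ denotes the $\Sym_m$-equivariant sections that are trivial near the fat diagonal and whenever a point is near $\partial_-$.
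\end{enumerate}

\section{Admissible local systems}\label{systems}

A \emph{system} on a space over $A_g$ is a local system of $\Fp$-chain complexes, that is, a functor from the space to the derived $\infty$-category of $\Fp$. The basic example is $\sH=\widetilde C_*(W)$. Its homology is $H=H_r(W)$, in degree $r$. Poincar\'e duality gives $\sH^\vee\simeq\sH[-d]$.

A system, space or spectrum has \emph{weight at least $w$} if it is $(wr-O(1))$-connected. A system is \emph{built from} a class of systems if it arises from them in a bounded number of rounds, each of which forms extensions, retracts and arbitrary finite direct sums.

\begin{definition}\label{def}
In the following, $a$, $b$, $e$ and $s$ are bounded integers, with $b,s\geq0$.
\begin{enumerate}[$(1)$]
\item A \emph{plain} system of weight $s+2a$ is one of the form $\sH^{\otimes s}[ad+e]$.
\item A \emph{cyclic} system is one of the form $((\sH^{\otimes b})^{\otimes p})_{h\Z/p}\otimes\sH^{\otimes s}[ad+e]$, where $b$ is odd and the weight $bp+s+2a$ is at least $\ell-1$.
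\item A system is \emph{negligible} if it has weight at least $2\ell-2$.
\item A system is \emph{admissible} if it is built from plain systems of weight $\geq1$, cyclic systems and negligible systems.
\item A system is \emph{polynomial} if for each $N$ it is built from plain systems and systems of weight at least $N$. Here the bounds may depend on $N$.
\end{enumerate}
\end{definition}

Polynomial systems are closed under tensor products, fibres and retracts.

\begin{lemma}\label{algebra}
\begin{enumerate}[$(i)$]
\item A polynomial system of weight at least $1$ is admissible.
\item If $\mathcal U$ and $\mathcal V$ are admissible, so are $\mathcal U\otimes\mathcal V$ and $(\mathcal U^{\otimes i})_{h\Sym_i}$ for $i\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Take $N=2\ell-2$. None of the systems occurring in the construction has homology near degree $r/2$. Hence the truncation $\tau_{\geq r/2}$ preserves all the extensions involved. It kills the plain systems of weight $\leq0$. It leaves the other building blocks, and the given system, unchanged.

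$(ii)$ For tensor products it suffices to consider the building blocks. A product of plain systems is plain. A plain system of positive weight times a cyclic system is cyclic. All other products are negligible.

The extended power is negligible for $i\geq2\ell-2$, and it is a retract of $\mathcal U^{\otimes i}$ for $i<p$. Otherwise $p$ is bounded and $p\leq i<2p$. It is then a retract of $(\mathcal U^{\otimes p})_{h\Z/p}\otimes\mathcal U^{\otimes (i-p)}$.

The functor $(-)^{\otimes p}_{h\Z/p}$ preserves retracts. It takes an extension or direct sum to a system built from its values on the terms and from tensor products of the terms. So again we need only consider the building blocks. A plain system of weight $1$ has odd $s$, and is taken to a cyclic system of weight $p$. The other building blocks are taken to negligible systems, because $2p$ and $p(\ell-1)$ are at least $2\ell-2$.
\end{proof}

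Consider now parametrized pointed spaces whose fibres have weight at least $1$. We call such a space admissible, or polynomial, if its system of reduced chains is.

\begin{lemma}\label{spaces}
\begin{enumerate}[$(i)$]
\item If two terms of a fibre sequence $Z'\to Z\to Z''$ of such spaces are admissible, so is the third. The same holds for polynomial spaces.
\item If $\mathbb X$ is a parametrized spectrum of weight at least $1$ and $C_*\mathbb X$ is admissible, then $\Omega^\infty\mathbb X$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
The cobar construction gives $\widetilde C_*\Omega Z$ a natural tower with layers $(\widetilde C_*Z[-1])^{\otimes i}$, $i\geq1$. The bar construction gives $\widetilde C_*Z$ a natural filtration with quotients $(\widetilde C_*\Omega Z[1])^{\otimes i}$. For a fibre sequence, it also filters $C_*Z$ with quotients $C_*Z'\otimes(\widetilde C_*\Omega Z''[1])^{\otimes i}$, $i\geq0$. In each case the part with $i\geq N$ has weight at least $N$. Both properties therefore pass to loop spaces, to deloopings and to total spaces. Rotating the fibre sequence proves $(i)$. Part $(ii)$ follows from tower (b) and Lemma \ref{algebra}.
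\end{proof}

The next lemma lets us pass to subquotients when there are fewer than $p$ tensor factors.

\begin{lemma}\label{modules}
Let $s<p$ be bounded. Let $M$ be a subquotient, as a $\pi_1A_g$-module, of a finite direct sum of modules $H^{\otimes t}$ with $t\leq s$ and $t\equiv s\bmod2$. Then $M$ is built from bounded shifts of such modules $H^{\otimes t}$.
\end{lemma}

\begin{proof}
We first consider finite-dimensional representations of the split algebraic group $SO_{2g}$ over $\Fp$; see \cite[II.2]{J}. Let $\Lambda$ be the set of partitions of $s,s-2,\dots$, regarded as dominant weights. For an order ideal $\Lambda'\subset\Lambda$, let $\mathcal C(\Lambda')$ consist of the representations whose dominant weights lie in $\Lambda'$. Let $\Delta(\mu)$ and $L(\mu)$ be the Weyl module and the simple module of highest weight $\mu$. Let $T(\mu)$ be the tensor product of the exterior powers of $H$ given by the columns of $\mu$. It has highest weight $\mu$ with multiplicity one, and it is a summand of $H^{\otimes|\mu|}$ because $|\mu|<p$.

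Suppose that $\mu$ is maximal in $\Lambda'$ and that $V\in\mathcal C(\Lambda')$. The maps
\[
\Delta(\mu)\otimes V_\mu\to V,\qquad\Delta(\mu)\to T(\mu),\qquad\Delta(\mu)\to L(\mu)
\]
are bijective in weight $\mu$. So their kernels and cokernels lie in $\mathcal C(\Lambda'\setminus\{\mu\})$. Induction on $|\Lambda'|$ now gives two facts. Every object of $\mathcal C(\Lambda)$ is built from bounded shifts of the $T(\mu)$. Every object also has a filtration of bounded length with semisimple quotients.

The group $\pi_1A_g$ is perfect, and its image in $\pi_1E_g$ contains the commutator subgroup. So its image in $O_{g,g}(\Z)$ is the commutator subgroup, and it acts on $H$ through all of $\Omega^+_{2g}(\Fp)$. The weights in $\Lambda$ are $p$-restricted, so the $L(\mu)$ remain simple over this group \cite{St}. Hence $M$ has a filtration of bounded length whose quotients are direct sums of modules $L(\mu)$. The first fact applies to these quotients.
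\end{proof}

The description by partitions in the next proof is a mod $p$ version of the calculation of twisted Miller--Morita--Mumford classes in \cite{KRW1,KRW2}.

\begin{proposition}\label{twisted}
Let $\mathcal U$ be an admissible system on $A_g$. If $H_j(A_g;\mathcal U)\neq0$, then $j=ad+O(1)$ for an integer $a$, or $j\geq(\ell-1)d-O(1)$.
\end{proposition}

\begin{proof}
It suffices to treat plain and cyclic systems. All statements below are made in a fixed range of degrees, with $g$ large.

Let $S$ be a finite set, and let $\mathcal W^S$ be the $S$-fold fibre power of the interior of the $W$-bundle over $A_g$. It is stratified by the partitions $\pi$ of $S$. The stratum of $\pi$ is the fibrewise configuration space of $|\pi|$ points, and has an oriented normal bundle of rank $d(|S|-|\pi|)$. In a framed manifold a point is equivalent to a framed embedded disc. So the stratum is the fibre of the Pontryagin--Thom map for $W$ with $|\pi|$ discs removed, and it is acyclic by Theorem \ref{grw}.

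All codimensions are even. Therefore $H^*(\mathcal W^S)$ has a basis consisting of the classes dual to the closures of the strata, and the permutations of $S$ permute this basis. The classes pulled back from $\mathcal W^{S\setminus\{i\}}$ are spanned by the partitions that have $\{i\}$ as a block. We divide out these classes for all $i$, use $C_*W=\Fp\oplus\sH$, and dualize. This shows that $H_*(A_g;\sH^{\otimes S})$ is the permutation module on the partitions of $S$ without singletons. The partition $\pi$ lies in degree
\[
d(|S|-|\pi|)=r|S|+r\,\varepsilon(\pi),\qquad \varepsilon(\pi)=\sum_{\beta\in\pi}(|\beta|-2).
\]
This is a multiple of $d$, which settles the plain case.

For a cyclic system of weight $w$, let $\Z/p$ act on $S$ with $b$ free orbits and $s$ fixed points. We claim that an invariant partition without singletons has $\varepsilon(\pi)\geq p-2$. If some invariant block contains a moved point, then it has at least $p$ elements, and the claim follows. Otherwise the moved points are partitioned by blocks that are permuted freely. As $b$ is odd, one of these blocks has odd size, so at least $3$ elements. Its orbit contributes at least $p$ to $\varepsilon(\pi)$.

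Thus $H_*(A_g;\sH^{\otimes S}[ad+e])$ is free over $\Fp[\Z/p]$ below degree $(w+p-2)r+e$. In this range the homology of the homotopy orbits is the module of coinvariants. It therefore lies in degrees congruent to $e$ modulo $d$. Finally, $w+p-2\geq2\ell-2$.
\end{proof}

\section{Bands of cells}\label{bands}

Let $F_g$ be the fibre of $E_g\to B_g$. It is connected, because this map is onto on fundamental groups. By varying the base point, we regard $F_g$ as a pointed space parametrized over $A_g$.

\begin{proposition}\label{key}
The homotopy groups of $F_g$ below degree $r-O(1)$ are finite $2$-groups, and the system $\widetilde C_*F_g$ is admissible.
\end{proposition}

\begin{proof}
The space $\Omega F_g$ is the fibre over the identity of $\Emb^{\rm fr}\to\mathrm{End}(X,\lambda)$. Let the source vary over the open subsets of $W$ that contain $\partial_-$. Then $\mathrm{End}(X,\lambda)$ and $\Map(X,X)$ become cofunctors of degree $\leq2$ and $\leq1$ in the sense of \cite{W2}. So there are compatible maps $T_2\to\mathrm{End}(X,\lambda)$ and $T_1\to\Map(X,X)$. The fibre of $\mathrm{End}(X,\lambda)\to\Map(X,X)$ is $\Omega^\infty\mathbb Y$, where
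\[
\mathbb Y=\bigl(X^\vee\wedge X^\vee\wedge S^{d\sigma-1}\half\bigr)^{h\Sym_2}.
\]
By tower (c), $\Omega F_g$ is obtained by a bounded number of fibrations from a space of weight at least $2\ell-2$ and the spaces
\[
L_1'=\fib(T_1\to\Map(X,X)),\quad L_2'=\fib(L_2\to\Omega^\infty\mathbb Y),\quad L_m\ \ (3\leq m\leq2\ell-1).
\]
All this is natural for framed diffeomorphisms, and so is parametrized over $A_g$.

\smallskip
\emph{Step 1: the space $L_1'$ is admissible.}
Apply tower (a) to the target $K$. Up to a space of weight at least $2\ell-2$, this decomposes $L_1'$ into the spaces $\Omega^\infty(X^\vee\wedge\mathbb D_iK)$ with $2\leq i\leq2\ell-2$. The chains of these spectra are
\[
\sH^\vee\otimes(C_*\partial_i\otimes\sH^{\otimes i})_{h\Sym_i}.
\]
For $i<p$ this is a retract of a sum of plain systems of weight $i-1$. For $i\geq p$ we have $i<2p$, so it is a retract of the corresponding $\Z/p$-orbits. The homology of $\partial_i$ lies in one degree, and has a filtration of length $p$ with trivial $\Z/p$-action on the quotients. Hence the system is built from cyclic systems with $b=1$ and weight $i-1\geq \ell$. Now apply Lemma \ref{spaces}.

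\smallskip
\emph{Step 2: the functor $\Gamma_m$ and the spaces $Z_m$.}
Write $(\mathrm{Conf}_m,\partial)$ for the configuration space relative to the region where sections are trivial. It is equivalent to a finite free $\Sym_m$-CW pair, and $\mathrm{Conf}_m$ is simply connected. For an equivariant parametrized spectrum $\mathbb X$, finiteness and the norm equivalence give
\begin{equation}\label{sections}
C_*\Gamma_m(\mathbb X)\simeq C^*(\mathrm{Conf}_m,\partial;C_*\mathbb X)_{h\Sym_m}.
\end{equation}
With constant coefficients, $C^*(\mathrm{Conf}_m,\partial)$ is the reduced cochain complex of $K^{\wedge m}$ modulo the fat diagonal. The fat diagonal is the homotopy colimit of the partial diagonals. So this complex has an equivariant filtration with quotients
\begin{equation}\label{chains}
\bigoplus_{\pi_0<\dots<\pi_t}(\sH^\vee)^{\otimes\pi_t}[-t],\qquad0\leq t<m .
\end{equation}
The sum runs over chains of partitions of $\{1,\dots,m\}$ starting at the discrete partition, and there is one tensor factor for each block of $\pi_t$. The same holds integrally. In particular, $\Gamma_m$ lowers weight by at most $m$.

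By the Fadell--Neuwirth fibrations, the fibre of $Z_m$ at $x$ is the total fibre, based at $x_m$, of the cube
\begin{equation}\label{cube}
I\mapsto W\setminus\{x_i:i\in I\},\qquad I\subset\{1,\dots,m-1\}.
\end{equation}
The reduced chains of each vertex are an extension of $\sH$ by copies of $\Fp[d-1]$. For fixed $x$ the cube is equivalent to $I\mapsto K\vee\bigvee_IS^{d-1}$, with the collapse maps. So $Z_m$ has weight at least $2m-2$ by the Hilton--Milnor theorem. By Lemma \ref{spaces}$(i)$, it is polynomial over the fibrewise ordered configuration space.

\smallskip
\emph{Step 3: the layers with $2\leq m<p$.}
Apply tower (a) fibrewise to $Z_m$. The fibre of $L_m\to\Gamma_m(P_{\ell-1}Z_m)$ has weight at least $\ell(2m-2)-m\geq2\ell-2$. The remaining layers are $\Omega^\infty\Gamma_m(\mathbb D_iZ_m)$ with $1\leq i<\ell$.

As $i$ and $m$ are smaller than $p$, the homotopy orbits for $\Sym_i$ and $\Sym_m$ are retracts. By \eqref{sections} and \eqref{chains}, the system $C_*\Gamma_m(\mathbb D_iZ_m)$ is therefore polynomial. Its weight is at least $i(2m-2)-m$, which is positive unless $(m,i)=(2,1)$. Lemmas \ref{algebra} and \ref{spaces} show that $L_m$ is admissible for $3\leq m<p$. They also show that the fibre of $L_2\to\Omega^\infty\Gamma_2(\Sigma^\infty Z_2)$ is admissible.

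\smallskip
\emph{Step 4: the space $L_2'$.}
The cofunctor $L_2$ is homogeneous of degree $2$. Its map to $\Omega^\infty\mathbb Y$ thus factors through the homogeneous quadratic part of the target, and is determined by evaluation on pairs of points. There it has the following description. A point of $Z_2$ over $x$ is a path in $W\times W$ from $x$ to another point off the diagonal. The collapse onto the diagonal turns this path into a loop in $S^{d\sigma}$. Hence $L_2\to\Omega^\infty\mathbb Y$ factors through the map of spectra
\[
\Gamma_2(\Sigma^\infty Z_2)\longrightarrow\Gamma_2(S^{d\sigma-1}\half)\longrightarrow\mathbb Y .
\]
Let $\mathbb X'$ be the fibre of this composite.

We have $Z_2\simeq S^{d-1}\wedge(\Omega W)_+$, and $\Sigma^\infty Z_2\to S^{d\sigma-1}$ has degree $\pm1$ on the bottom cell. So the fibre of this map has weight at least $3$. After inverting $2$, the fibre of the first map above therefore has weight at least $1$. The second map forgets the trivialization on the diagonal. Its cofibre $(X^\vee\wedge S^{d\sigma-1}\half)^{h\Sym_2}$ also has weight at least $1$.

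Thus $\mathbb X'\half$ has weight at least $1$. The groups $\pi_j\mathbb X'$ with $j\geq0$ are finitely generated, so they are finite $2$-groups for $j<r-O(1)$. Moreover $C_*\mathbb X'$ is polynomial, being the fibre of a map of polynomial systems. By Lemma \ref{algebra}$(i)$ it is admissible. By Step 3, the map $L_2'\to\Omega^\infty\mathbb X'$ has admissible fibre.

\smallskip
\emph{Step 5: the space $L_m$ is admissible for $p\leq m\leq2\ell-1$.}
Now $p$ is bounded and $m<2p$. The fibre of $L_m\to\Omega^\infty\Gamma_m(\Sigma^\infty Z_m)$ has weight at least $3m-4\geq2\ell-2$. By \eqref{sections} and transfer, it suffices to prove that
\begin{equation}\label{orbit}
C^*(\mathrm{Conf}_m,\partial;\widetilde C_*Z_m)_{h\Z/p}
\end{equation}
is admissible, where $\Z/p$ is generated by a $p$-cycle. Filter $\widetilde C_*Z_m$ by its homology groups. The part of weight at least $2\ell-2+m$ contributes a negligible system. There remain boundedly many groups $\widetilde H_j(Z_m)$, with $j=ur+O(1)$ and
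\[
2m-2\leq u\leq2\ell-3+m .
\]
Since $u<4m-4$, we have $\widetilde H_j(Z_m)\cong\widetilde H_{j-1}(\Omega Z_m)$.

The loop space homology of $W\setminus\{x_1,\dots,x_{m-1}\}$ is the tensor algebra on $H$, in degree $r-1$, and on classes $t_1,\dots,t_{m-1}$ of degree $d-2$. The $t_i$ come from small spheres around the $x_i$, so this description is $\pi_1A_g$-equivariant. For fixed $x$ the cube \eqref{cube} has compatible sections. Hence $\widetilde H_*(\Omega Z_m)$ injects into this algebra. Its image dies when any one $t_i$ is set to zero, so it lies in the span of the words that contain every $t_i$. It follows that $\widetilde H_j(Z_m)$ is a submodule of a sum of modules $H^{\otimes s}$ with $s\equiv u\bmod2$ and
\[
s\leq u-(2m-2)\leq2\ell-1-m\leq p-3 .
\]

The quotient of the fibrewise configuration space by $\Z/p$ has fundamental group $\pi_1A_g\times\Z/p$. Filter $\widetilde H_j(Z_m)$ by the powers of the augmentation ideal of $\Fp[\Z/p]$. The quotients are pulled back from $A_g$, and Lemma \ref{modules} applies to them. We may thus replace $\widetilde C_*Z_m$ in \eqref{orbit} by a plain system $\mathcal V$ of weight $u\geq2m-2$ with trivial action. Then \eqref{orbit} becomes $C^*(\mathrm{Conf}_m,\partial)_{h\Z/p}\otimes\mathcal V$.

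Now use \eqref{chains}. A free orbit of chains contributes a plain system of weight at least $m-2\geq1$. For an invariant chain, the partition $\pi_t$ is invariant, and there are two cases.
\begin{itemize}
\item The $p$ moved points are singletons. The contribution is cyclic with $b=1$, since its weight is at least $m-2\geq\ell-1$.
\item The moved points lie in one block. Then $|\pi_t|\leq m-p+1$. The contribution has weight at least $m+p-3\geq2\ell-2$, and is negligible.
\end{itemize}

\smallskip
\emph{Step 6: conclusion.}
We have decomposed $\Omega F_g$ into $\Omega^\infty\mathbb X'$ and boundedly many admissible spaces. The latter have weight at least $1$, which proves the first assertion.

Loop the decomposition once, pass to base point components and localize at $p$. Every term now has weight at least $1$, and is admissible by Lemma \ref{spaces}. Delooping twice shows that the reduced chains of the universal cover of $F_g$ are admissible. As $\pi_1F_g$ is a finite $2$-group, the transfer exhibits $\widetilde C_*F_g$ as a natural retract of them.
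\end{proof}

\begin{theorem}\label{cells}
There are constants $c$ and $d_{\min}$, depending only on $\ell$, with the following property. Let $p>\ell$, let $d\geq d_{\min}$ with $d\equiv12\bmod16$, and let $0\leq e\leq d-c-2$. Then $\Omega^e\Psi_d$ has a $p$-local CW structure in which every cell other than the base point has dimension either at least $(\ell-1)(d-c-e)$ or in one of the bands
\[
[\,a(d-c-e),\ a(d+c)\,],\qquad1\leq a\leq\ell-2 .
\]
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the system on $B$ given by the reduced chains of the fibres of $E\to B$. It has weight at least $1$. Apply Proposition \ref{key}, Lemma \ref{algebra} and Proposition \ref{twisted}, and let $g\to\infty$. For $i\geq1$ we obtain
\begin{equation}\label{vanishing}
H_j(A;\mathcal F^{\otimes i})\neq0\ \Longrightarrow\ j=ad+O(1)\text{ with }a\geq1,\ \text{ or }\ j\geq(\ell-1)d-O(1).
\end{equation}

Put $B'=\fib(B\to R)$ and $E'=\fib(E\to R)=E\times_BB'$. The space $B'$ is acyclic. There is a fibre sequence $A\to E'\to\Phi$, so $E'$ and $\Phi$ have the same homology. Set
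\[
U_i=C_*(B';\mathcal F^{\otimes i}),\qquad V_i=C_*(E';\mathcal F^{\otimes i}).
\]
By the projection formula there are cofibre sequences $U_{i+1}\to V_i\to U_i$. In particular $U_1\simeq\widetilde C_*\Phi$. As $U_i$ has weight at least $i$, these sequences show that
\begin{equation}\label{descent}
\widetilde H_j(\Phi)\neq0\ \Longrightarrow\ H_{j-i+1}(V_i)\neq0\text{ for some }i\geq1 .
\end{equation}
If $j\leq(\ell-1)d$, then $i$ is bounded.

The space $\Phi$ is connected and nilpotent. By Proposition \ref{key} it is $\Z\half$-acyclic in low degrees, so $\pi_1\Phi$ is a nilpotent $2$-torsion group. It therefore acts trivially on the $\Fp$-homology of the universal cover, and $H_*(\Phi;M)=H_*(\Phi)\otimes M_{\pi_1\Phi}$ for every $\Fp[\pi_1\Phi]$-module $M$.

Suppose that $\widetilde H_j(\Phi)\neq0$ and $j<(\ell-1)d-O(1)$. By \eqref{descent} and the Serre spectral sequence of $A\to E'\to\Phi$, we can write
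\[
j=j'+j''+i-1,\qquad H_{j'}(\Phi)\neq0,\qquad H_{j''}(A;\mathcal F^{\otimes i})\neq0 .
\]
By \eqref{vanishing}, $j-j'$ is within a bounded distance of a positive multiple of $d$. If $j'>0$, repeat the argument with $j'$. After fewer than $\ell$ steps we reach degree $0$. Hence $j=ad+O(1)$ with $a\geq1$.

For a suitable $c$, the reduced homology of the simply connected space $\Phi_{(p)}$ thus lies in the set of degrees described in the theorem for $e=0$. The homology of a loop space is a subquotient of the tensor algebra on the desuspended reduced homology. A word whose letters lie in bands $a_1,\dots,a_t$ has its degree lowered by $t\leq\sum a_i$. So each looping preserves this description, with $e$ increased by $1$.

Increase $c$ by $2$. By Proposition \ref{psi}$(i)$, the reduced homology of $\Omega^e\Psi_d$ then lies in the stated degrees. A simply connected $p$-local space of finite type has a minimal cell structure, with cells only in the degrees of its $\Fp$-homology.
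\end{proof}

\section{Proofs of Theorems \ref{top} and \ref{main}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{top}]
Let $c$ be as in Theorem \ref{cells}. Choose multiples $\delta_{\ell-2},\dots,\delta_1$ of $16$, in this order, such that
\[
\delta_i>2c+e_i,\qquad\text{where }e_i=\delta_{i+1}+\dots+\delta_{\ell-2}.
\]
These numbers depend only on $\ell$. Let $d_0$ be the least integer congruent to $12$ modulo $16$ that exceeds both $d_{\min}$ and $k+c+e_0+2$. Put $d_i=d_{i-1}+\delta_i$ and $N=d_{\ell-2}+2$. Then $N-k$ is bounded in terms of $\ell$, and
\begin{equation}\label{gap}
d_{i-1}+c<d_i-c-e_i .
\end{equation}
For $(i)$ it suffices to show that $\pi_nY_k\to\pi_nY_{N+1}$ vanishes at each prime $p>\ell$. As $Y_{N+1}$ is $N$-connected \cite[Essay V]{KS}, we may assume that $n>N$.

Localize at $p$, and put $\Psi^{(i)}=\Omega^{e_i}\Psi_{d_i}$. Since $d_i+e_i+2=N$, this space maps to $\Omega^NY_{d_i}$. Give it the cell structure of Theorem \ref{cells}. Let $Z^{(i)}$ be its skeleton of dimension $(\ell-2-i)(d_i+c)$. Note that $Z^{(\ell-2)}$ is a point.

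Let $y\colon S^{n-N}\to\Omega^NY_k$ represent an element of $\pi_nY_k$. We show by induction on $i$ that its image in $\Omega^NY_{d_i}$ factors through $Z^{(i)}$.

Since $k<d_0$, the image in $\Omega^NY_{d_0}$ lifts to $\Psi^{(0)}$ by Proposition \ref{psi}$(ii)$. We have
\[
n-N<(\ell-1)k<(\ell-1)(d_0-c-e_0).
\]
So a cellular lift meets only cells in the bands $a\leq\ell-2$, and it lands in $Z^{(0)}$.

For $i\geq1$, Proposition \ref{psi}$(ii)$ shows that the composite
\[
Z^{(i-1)}\longrightarrow\Omega^NY_{d_{i-1}}\longrightarrow\Omega^NY_{d_i}
\]
lifts to $\Psi^{(i)}$. By \eqref{gap},
\[
\dim Z^{(i-1)}\leq(\ell-1-i)(d_{i-1}+c)<(\ell-1-i)(d_i-c-e_i).
\]
A cellular lift therefore meets only the bands $a\leq\ell-2-i$, and it lands in $Z^{(i)}$. This completes the induction. For $i=\ell-2$ it shows that the image of $y$ is null, which proves $(i)$.

The map $\pi_n\Top\to\pi_nY_{k+C}$ factors through $\pi_nY_k$, so it vanishes after inverting $\ell!$. The exact sequence of $\Top(k+C)\to\Top\to Y_{k+C}$ gives $(ii)$.
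\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $C\geq5$ be as in Theorem \ref{top}, and put $k=\lceil n/\ell\rceil+C$. We may assume that $k<n$. Homotopy spheres are stably parallelizable \cite{KM}, so $\pi_n\Top\to\pi_n(\Top/O)=\Theta_n$ is onto. By Theorem \ref{top}$(ii)$, the product of $\Sigma^n$ with some power of $\ell!$ lies in the image of
\[
\pi_n\Top(k)\longrightarrow\pi_n(\Top(k)/O(k))\longrightarrow\Theta_n .
\]
The order of $\Sigma^n$ is prime to $\ell!$, so $\Sigma^n$ itself lies in this image. By Section \ref{gromoll} it belongs to $\Gamma^n_{n-k}$. This is $(i)$, with $C+1$ in place of $C$. Part $(ii)$ follows from the theorem of Wrazidlo \cite{Wr} quoted in the introduction.
\end{proof}

\section{Applications}\label{applications}

The homotopy spheres with a standard special generic map into $\R^q$ form a subgroup $F^n_q\subset\Theta_n$ that contains $\Gamma^n_q$ \cite{Wr}. As long as $q/n$ stays away from $1$, only finitely many primes can obstruct membership in it.

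\begin{corollary}
Let $0<\epsilon<1$. For all sufficiently large $n$ and all $q\leq(1-\epsilon)n$, every prime that divides the index of $\Gamma^n_q$ or of $F^n_q$ in $\Theta_n$ is at most $1+1/\epsilon$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\ell=\lfloor1/\epsilon\rfloor+1$. Then $n/\ell+C\leq\epsilon n$ for large $n$.
\end{proof}

\begin{example}
For an odd prime $p$, Cohen \cite{Co} constructed nonzero $p$-primary elements $\zeta_j$ in the stable stems $n=2(p-1)(p^{j+1}+1)-3$. The image of $J$ has no $p$-torsion in these stems. So the $\zeta_j$ are represented by homotopy spheres of $p$-power order that do not bound parallelizable manifolds. By Theorem \ref{main}, these spheres have special generic maps into $\R^q$ for all $q\leq\frac{p-2}{p-1}n-C(p-1)$.
\end{example}

The same results can be read as statements about a fixed disc, or about Euclidean bundles of a fixed rank.

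\begin{corollary}
Let $C\geq 5$ be as in Theorem \ref{top}, and let $7\leq n\leq\ell(k-C)$.
\begin{enumerate}[$(i)$]
\item If $k<n$, then $\pi_{n-k-1}\Diff_\partial(D^k)\to\Theta_n$ is onto after inverting $\ell!$.
\item For every stable Euclidean bundle over $S^{n+1}$, its product with some power of $\ell!$ is represented by a bundle with fibre $\R^k$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both parts follow from Theorem \ref{top}$(ii)$, the first as in the proof of Theorem \ref{main}.
\end{proof}

\begin{remark}
Some hypothesis on the order is necessary in Theorem \ref{main}, since the Milnor spheres have no special generic map into $\R^3$ \cite{Wr}. We have not estimated $C(\ell)$, and we do not claim that the slope $\frac{p-2}{p-1}$ is optimal for $p$-primary spheres.

For Theorem \ref{top}, the slope $p-1$ is a natural barrier. At an odd prime, $\pi_n\Top$ surjects onto the $n$-th stable stem, and the image of $\pi_n\Top(k)$ desuspends to $\pi_{n+k}(S^k)$. The $p$-local stable range for $S^k$, with $k$ odd, ends near the stem $(p-1)k$. A larger slope would thus force all $p$-primary stable homotopy classes in large stems to desuspend beyond that range.
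\end{remark}

\end{document}
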